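\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm,enumerate}

\title[Top local cohomology modules are faithful]{Top Local Cohomology Modules of\\ Equicharacteristic Domains are Faithful}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\inc}{\subseteq}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Rb}{\overline{R}}
\newcommand{\Rh}{\widehat{R}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
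\DeclareMathOperator{\Ass}{Ass}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\cd}{cd}

\begin{document}

\begin{abstract}
Let $R$ be a Noetherian domain and $I$ a proper ideal of cohomological dimension $c$. We prove that $H^c_I(R)$ is faithful if $R$ contains a field, which answers a question of Hochster and Jeffries. Without a field, it is faithful for $c\le 2$, and there are counterexamples for every $c\ge3$. In the same two cases we compute the annihilator of the top local cohomology of any finitely generated module over any Noetherian ring, and we prove Hellus's conjecture on the associated primes of Matlis duals. We also prove that cohomological dimension persists in solid algebras.
\end{abstract}

\subjclass[2020]{Primary 13D45}

\maketitle

\section{Introduction}\label{intro}

Rings in this paper are commutative, and $R$ always denotes a Noetherian ring. For an ideal $I$ and an $R$-module $M$, the \emph{cohomological dimension} $\cd(I,M)$ is the supremum of the integers $i$ with $H^i_I(M)\ne0$; it is $-\infty$ if there are none. When $R$ is local, $E$ is an injective hull of its residue field and $D(-)=\Hom_R(-,E)$.

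Our starting point is the following problem of Hochster and Jeffries \cite[Question~1.1]{HJ}.

\begin{question}\label{mainqu}
Let $R$ contain a field, let $I$ be a proper ideal, and set $c=\cd(I,R)$. Is $H^c_I(R)$ faithful whenever $R$ is a domain? Equivalently, does its annihilator always have height zero?
\end{question}

The problem grew out of Lynch's conjecture \cite{Ly}, which predicts that $R/\Ann H^c_I(R)$ has the same dimension as $R$ when $R$ is local. That conjecture fails for nonequidimensional rings, by examples of Bahmanpour \cite{Bah} and of Singh and Walther \cite{SW2}. It also fails in mixed characteristic: Datta, Switala, and Zhang \cite{DSZ} found a top local cohomology module of $\ZZ_2[[x_0,\dots,x_5]]$ that is killed by $2$.

On the positive side, the regular case of Question~\ref{mainqu} goes back to Huneke and Koh \cite{HK} and Lyubeznik \cite{Lyu}; see also \cite{BE}. Hochster and Jeffries settled the case where $R$ has characteristic $p>0$ and $I$ is generated up to radical by $c$ elements, and the case of pure subrings of regular domains containing a field \cite[Theorems~2.6 and~2.9]{HJ}. For a finitely generated module $M$ with $c=\cd(I,M)$, the annihilator of $H^c_I(M)$ was computed by Atazadeh, Sedghi, and Naghipour \cite{ASN} when $c=\dim M$. Fathi \cite{Fa} gave general bounds for it and computed it in further cases, among them $c\le1$. His introduction surveys the other partial results.

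We answer Question~\ref{mainqu} in full, by showing that Fathi's lower bound is an equality.

\begin{theorem}\label{thmA}
Let $M$ be a finitely generated $R$-module with $IM\ne M$, and let $c=\cd(I,M)$. Assume that $R$ contains a field or that $c\le2$. Then
\[ \Ann_R H^c_I(M)=\Ann_R(M/M'), \]
where $M'$ is the largest submodule of $M$ with $\cd(I,M')<c$. In particular, if $R$ is a domain and $M=R$, then $H^c_I(R)$ is faithful.
\end{theorem}

It follows that Lynch's conjecture is true for equidimensional local rings containing a field. The bound $c\le2$ is sharp: for all $c\ge3$ and $n\ge2$, there is a $c$-generated ideal $I$ in a polynomial ring $S$ over $\ZZ$ with $\Ann_S H^c_I(S)=nS$ (Proposition~\ref{examples}). Torsion is the only obstruction. Indeed, if the top local cohomology module of a local domain is not faithful, then it is killed by a power of the residue characteristic, and we determine the radical of its annihilator (Theorem~\ref{mixed}). We do not determine the annihilator itself in that situation.

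Over a local domain, a stronger property than faithfulness is that $D(H^c_I(R))$ contain an element with zero annihilator. Hellus \cite{He1}, \cite[\S1.2]{He2} conjectured that for every local ring $R$ and every ideal $I=(x_1,\dots,x_c)$ with $c\ge1$,
\begin{equation}\label{hellus}
\Ass_R D(H^c_I(R))=\{P\in\Spec R \mid H^c_I(R/P)\neq0\}.
\end{equation}
The analogous statement for all local cohomology modules of a regular local ring containing a field is a theorem of Lyubeznik and Y{\i}ld{\i}r{\i}m \cite{LY} in positive characteristic, and of Mahmut\c{c}epo\u{g}lu \cite{Mah} in characteristic zero. In \S\ref{duals} we compute the left side of \eqref{hellus} over any local ring, and obtain the following result. It places no condition on the number of generators of $I$.

\begin{theorem}\label{thmB}
Let $R$ be local, and let $c\geq1$ be an integer with $c\ge\cd(I,R)$. If $R$ contains a field or $c\le2$, then \eqref{hellus} holds.
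\end{theorem}

Finally, in \S\ref{perscd} we prove the conjecture of Hochster and Jeffries on solid algebras \cite[Conjecture~3.1]{HJ}, in every characteristic.

\section{Main results}\label{main}

We begin with standard facts, which we use freely.

\begin{lemma}\label{basic}
Let $I$ be an ideal of $R$.
\begin{enumerate}[\rm(a)]
\item If $c\ge\cd(I,R)$, then $H^i_I(N)=0$ for all $i>c$ and all $R$-modules $N$. The functor $H^c_I(-)$ is right exact, and is isomorphic to $H^c_I(R)\otimes_R-$.
\item If $M$ and $N$ are finitely generated and $\Supp N\inc\Supp M$, then $\cd(I,N)\le\cd(I,M)$. Hence $\cd(I,M)$ is the maximum of $\cd(I,R/P)$ over the minimal primes $P$ of $\Supp M$.
\end{enumerate}
\end{lemma}

For (a), see \cite[Lecture~9]{24H}; for (b), see \cite{DNT} or \cite[Lemma~3.1]{Fa}. A prime $P$ is \emph{attached} to an $R$-module $H$ if $H/PH$ is faithful over $R/P$.

\begin{lemma}\label{attached}
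For any $R$-module $H$, each minimal prime $P$ of $\Ann H$ is attached to $H$.
\end{lemma}

\begin{proof}
Write $P=(\Ann H:x)$ with $x\in R$. Then $xH$ has annihilator $P$, and it is a quotient of $H/PH$.
\end{proof}

The next two propositions contain the substance of Theorem~\ref{thmA}. They share the following hypothesis.

\begin{enumerate}[$(\ast)$]
\item $R$ is complete local, $c\ge\cd(I,R)$, and $P$ is a prime such that $H^c_I(\Rb)$ is faithful over $\Rb=R/P$. Moreover, $N$ is a finitely generated $R$-module, and $y\in N$ is an element such that the map $R\to N$, $1\mapsto y$, induces zero on $H^c_I$.
\end{enumerate}

We write $\kappa$ for the fraction field of $\Rb$, and $\overline r$ for the image of $r$ in $\Rb$.

The proof of \cite[Theorem~2.6]{HJ} uses the Frobenius map to regard a thickening of $\Rb$ as a module over a copy of $\Rb$. We keep this idea, but use an infinitesimal neighborhood of a diagonal, as in Grothendieck's construction of differential operators. This works in characteristic zero as well.

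\begin{proposition}\label{diagonal}
Assume $(\ast)$, and that $R$ and $\Rb$ have the same characteristic. Then $y$ maps to zero in $N_P$.
\end{proposition}

\begin{proof}
Suppose not. By Krull's intersection theorem there is an $h$ such that $y$ is nonzero in $N_P/P^hN_P$. Let $C=R/P^h$.

Either $R$ contains a field, or its residue characteristic $p$ is positive and $p\notin P$. By Cohen's structure theorem there is then a power series ring $A$, over a field or a complete discrete valuation ring, with a map $A\to R$ such that $A\to\Rb$ is injective and module-finite. The ring $C$ is also module-finite over $A$. If $L$ is the fraction field of $A$, then $\Rb\otimes_AL=\kappa$ and $C\otimes_AL=C_P$.

Let $S=C\otimes_A\Rb$, and let $\fd$ be the kernel of the multiplication map $S\to\Rb$. This prime meets $A$ in zero, so $S_\fd$ is a localization of $C_P\otimes_L\kappa$. Hence $S_\fd$ is Artinian and faithfully flat over $C_P$. Choose $t$ with $\fd^tS_\fd=0$, and put $T=S/\fd^t$. The two tensor factors give ring homomorphisms
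\[ \alpha\colon R\to T,\qquad \beta\colon\Rb\to T. \]
For each $r\in R$, the element $\alpha(r)-\beta(\overline r)$ is nilpotent. Therefore $\alpha(I)T$ and $\beta(I\Rb)T$ have the same radical, and they define the same local cohomology functors on $T$-modules.

Let $N'=N\otimes_{R,\alpha}T$ and $y'=y\otimes1$. By faithful flatness, $y'$ is nonzero in $N'_\fd=N\otimes_RS_\fd$. Regard $N'$ as an $\Rb$-module through $\beta$. It is finitely generated, and $y'$ is not a torsion element, because $\beta$ sends nonzero elements outside $\fd T$. So there is an $\Rb$-linear map $\psi\colon N'\to\Rb$ with $w:=\psi(y')\ne0$.

By $(\ast)$ and Lemma~\ref{basic}(a), the map $T\to N'$ with $1\mapsto y'$ induces zero on $H^c_{\alpha(I)T}$, and hence on $H^c_{\beta(I\Rb)T}$. Thus the $\Rb$-linear composite
\[ \Rb\xrightarrow{\ \beta\ }T\xrightarrow{\ y'\ }N'\xrightarrow{\ \psi\ }\Rb \]
induces zero on $H^c_I(\Rb)$. This composite is multiplication by $w$, which contradicts faithfulness.
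\end{proof}

When $P$ contains a prime number $p$ that is nonzero in $R$, we use Witt vectors instead. For a ring $S$ of characteristic $p$, let $W_j(S)$ be the ring of $p$-typical Witt vectors of length $j$. Write $[w]=(w,0,\dots,0)$, and let $V^e\colon S\to W_{e+1}(S)$ be the additive map $a\mapsto(0,\dots,0,a)$. For $x=(x_0,\dots,x_e)$ we have
\[ [w]x=(wx_0,w^px_1,\dots,w^{p^e}x_e),\qquad p^ex=V^e(x_0^{p^e}),\qquad xV^e(a)=V^e(x_0^{p^e}a). \]
Also, $W_j(S)_{[w]}=W_j(S_w)$. The condition $c\le2$ enters through an observation of Serre \cite{Se}: global sections of the sheaf $W_j\mathcal O$ lift to $W_{j+1}\mathcal O$.

\begin{proposition}\label{witt}
Assume $(\ast)$, with $c\le2$. Suppose that $\Rb$ has characteristic $p>0$ and that the residue field of $R$ is perfect. Then $y$ maps to zero in $N_P$.
\end{proposition}

\begin{proof}
Suppose not. Choose $h$ such that $y$ is nonzero in $N_P/P^hN_P$, let $C=R/P^h$, and replace $N$ by $N/P^hN$. The map $C\to N$ with $1\mapsto y$ induces zero on $H^c_I$.

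Let $p^{e+1}$ be the characteristic of the Artinian local ring $C_P$, and let $\Lambda\inc C_P$ be a coefficient ring. It is the quotient of a Cohen ring of $\kappa$ by $p^{e+1}$. By the lifting property of Cohen rings \cite[Theorem~29.2]{Mat}, there is a ring homomorphism $\sigma\colon\Lambda\to W_{e+1}(\kappa)$ inducing the identity on residue fields. The ring $\Lambda$ is self-injective, and $\Ann_\Lambda(y/1)\inc p\Lambda=\Ann_\Lambda(p^e)$. Hence there is a $\Lambda$-linear map $\lambda\colon N_P\to\Lambda$ with $\lambda(y/1)=p^e$.

The maximal ideals of $C_P$ and $W_{e+1}(\kappa)$ are nilpotent and contain $p$. So we may fix a power $q$ of $p$ such that, in both rings, the $q$th power of an element depends only on its residue in $\kappa$. For $r\in C$, the image of $r^q$ in $C_P$ then lies in $\Lambda$, and $\sigma$ sends it to $[\overline r]^q$. Let $B\inc C$ be the subring generated by all $q$th powers. We obtain a ring homomorphism $B\to W_{e+1}(\Rb)$, which we also call $\sigma$. The initial component of $\sigma(b)$ is $\overline b$.

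The ring $\Rb$ is complete with perfect residue field, so it is module-finite over its subring of $q$th powers, which is the image of $B$. Since $PC$ is nilpotent, $C$ is module-finite over $B$. By the Eakin--Nagata theorem, $B$ is Noetherian. Let $I=(f_1,\dots,f_s)$, and put $\fb=(f_1^q,\dots,f_s^q)B$. Then $H^i_\fb=H^i_I$ on $C$-modules, and $\cd(\fb,B)=\cd(\fb,C)\le c$ by Lemma~\ref{basic}(b).

The composite $\theta\colon N\to N_P\xrightarrow{\lambda}\Lambda\xrightarrow{\sigma}W_{e+1}(\kappa)$ is $B$-linear, and $N$ is a finitely generated $B$-module. Clearing denominators, we find $0\ne w\in\Rb$ with $[w]\theta(N)\inc W_{e+1}(\Rb)$. The $B$-linear map
\[ \gamma\colon B\inc C\xrightarrow{\ y\ }N\xrightarrow{\ [w]\theta\ }W_{e+1}(\Rb) \]
induces zero on $H^c_\fb$. Make $\Rb$ a $B$-algebra through $\tau(b)=\overline b^{\,p^e}$. Then
\[ \gamma(b)=p^e[w]\sigma(b)=V^e\big(w^{p^e}\tau(b)\big), \]
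and there is an exact sequence of $B$-modules
\[ 0\longrightarrow\Rb\xrightarrow{\ V^e\ }W_{e+1}(\Rb)\longrightarrow W_e(\Rb)\longrightarrow0. \]

We claim that $V^e$ is injective on $H^c_\fb$, that is, that $H^{c-1}_\fb(W_{e+1}(\Rb))$ maps onto $H^{c-1}_\fb(W_e(\Rb))$. This is trivial if $c=0$. Otherwise $I\Rb\ne0$, since $H^c_I(\Rb)\ne0$. Consider the \v{C}ech complex of $W_j(\Rb)$ on $f_1^q,\dots,f_s^q$. Its terms are direct sums of modules $W_j(\Rb_f)$, where $f$ is a product of some of the $f_i$. As $\Rb$ is a domain, this complex has no cohomology in degree zero, which settles the case $c=1$. Its module of cocycles in degree one is $W_j(\Gamma)$, where $\Gamma\inc\kappa$ is the intersection of the rings $\Rb_{f_i}$ with $f_i\notin P$. The truncation $W_{e+1}(\Gamma)\to W_e(\Gamma)$ is surjective, which settles the case $c=2$.

By the claim, $w^{p^e}$ kills the image of the map $H^c_\fb(B)\to H^c_\fb(\Rb)=H^c_I(\Rb)$ induced by $\tau$. Since $\cd(\fb,B)\le c$, that image generates $H^c_I(\Rb)$ over $\Rb$. This contradicts faithfulness.
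\end{proof}

The main theorem is most naturally stated for arbitrary maps.

\begin{theorem}\label{maps}
Let $c\ge\cd(I,R)$, and assume that $R$ contains a field or that $c\le2$. A map $g\colon M\to N$ of finitely generated $R$-modules induces zero on $H^c_I$ if and only if $H^c_I(g(M))=0$.
\end{theorem}

\begin{proof}
The condition is clearly sufficient. Suppose that $H^c_I(g)=0$ but $H^c_I(g(M))\ne0$. By right exactness, $H^c_I(Ry)\neq0$ for some $y\in g(M)$. The map $R\to N$ with $1\mapsto y$ factors through $g$, so it induces zero on $H^c_I$.

Localize at a prime in the support of $H^c_I(Ry)$, and then pass to a flat local extension that is complete and has perfect residue field \cite[$0_{\mathrm{III}}$.10.3.1]{EGA}. By flat base change, these operations preserve our assumptions on $y$ and $c$. Let $P$ be a minimal prime of the annihilator of $H'=H^c_I(Ry)$. Then $P\supseteq\Ann(y)$, so $y$ is nonzero in $N_P$, and $H'/PH'\cong H^c_I(R/P)$. By Lemma~\ref{attached}, $(\ast)$ holds.

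If $R$ contains a field or $R/P$ has characteristic zero, this contradicts Proposition~\ref{diagonal}. In the remaining case it contradicts Proposition~\ref{witt}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
By Lemma~\ref{basic}(b), the submodules $M''\inc M$ with $\cd(I,M'')<c$ are closed under finite sums and under taking submodules. So there is a largest one, $M'$, and they are exactly the submodules of $M'$. Replacing $R$ by $R/\Ann M$, we may assume that $\cd(I,R)=c$. Apply Theorem~\ref{maps} to multiplication by $r\in R$ on $M$. It shows that $r$ kills $H^c_I(M)$ if and only if $H^c_I(rM)=0$, that is, if and only if $rM\inc M'$.

If $M=R$ is a domain, then every nonzero ideal has support $\Spec R$, and so $M'=0$.
\end{proof}

\begin{corollary}\label{minprimes}
Under the hypotheses of Theorem~\ref{thmA}, the primes attached to $H^c_I(M)$ are the $P\in\Supp M$ with $\cd(I,R/P)=c$. The minimal primes of $\Ann H^c_I(M)$ are the minimal primes $P$ of $\Supp M$ with $\cd(I,R/P)=c$.

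In particular, $\Ann H^c_I(R)$ has height zero when $M=R$. If in addition $R$ is local and equidimensional, then $\dim (R/\Ann H^c_I(R))=\dim R$.
\end{corollary}

\begin{proof}
Let $H=H^c_I(M)$. Attached primes contain $\Ann H$, so they lie in $\Supp M$, and we may assume that $M$ is faithful. Then $H/PH\cong H^c_I(M/PM)$ for each prime $P$, and this is nonzero exactly when $\cd(I,R/P)=c$. In that case, for $r\notin P$, the module $r(M/PM)$ has support $V(P)$. By Theorem~\ref{maps}, $r$ does not kill $H/PH$. This proves the first statement.

By Lemma~\ref{attached}, the minimal primes of $\Ann H$ are the minimal attached primes. By Lemma~\ref{basic}(b), a prime of $\Supp M$ contained in an attached prime is attached. The remaining statements follow.
\end{proof}

\section{Mixed characteristic}\label{mixedchar}

Proposition~\ref{diagonal} also limits the failure of faithfulness when $c\ge3$.

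\begin{lemma}\label{completion}
Let $R$ be a local domain and $c\ge\cd(I,R)$. Suppose that $H^c_I(R)$ is not killed by any integer that is nonzero in $R$. Then there is a prime $Q$ of $\Rh$ such that $Q\cap R=0$ and $H^c_I(\Rh/Q)$ is faithful over $\Rh/Q$. In particular, $H^c_I(R)$ is faithful.
\end{lemma}

\begin{proof}
Let $J'$ be the annihilator of $H^c_I(\Rh)$ in $\Rh$. It is a proper ideal, and $J'\cap R=\Ann H^c_I(R)$. We can choose a minimal prime $Q$ of $J'$ such that $\Rh/Q$ and $\Rh$ have the same characteristic. This is clear if $R$ contains a field. Otherwise $R$ has mixed characteristic $(0,p)$, and no power of $p$ lies in $J'$, so some minimal prime of $J'$ avoids $p$.

By Lemma~\ref{attached}, $H^c_I(\Rh/Q)$ is faithful over $\Rh/Q$. Proposition~\ref{diagonal}, applied with $N=\Rh$ to each $y\in J'$, gives $J'\Rh_Q=0$. Hence $Q$ is a minimal prime of $\Rh$, and $Q\cap R=0$ by flatness. Finally, $\Ann H^c_I(R)\inc Q\cap R$.
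\end{proof}

\begin{theorem}\label{mixed}
Let $R$ be a local domain, $I$ a proper ideal, and $c=\cd(I,R)$. Suppose that $J=\Ann H^c_I(R)$ is nonzero. Then $R$ has mixed characteristic $(0,p)$, we have $c\ge3$, and $\sqrt J$ is the intersection of the minimal primes $P$ of $pR$ with $\cd(I,R/P)=c$.
\end{theorem}

\begin{proof}
By Theorem~\ref{thmA}, $c\ge3$ and $R$ does not contain a field. Let $H=H^c_I(R)$. By Lemma~\ref{completion}, $p^nH=0$ for some $n$. Thus $H/pH=H^c_I(R/pR)$ is nonzero, and its annihilator has the same radical as $J$. Now apply Corollary~\ref{minprimes} to $R/pR$.
\end{proof}

Localizing at a prime in the support, we see that over any Noetherian domain the annihilator of a top local cohomology module has height at most one.

The next construction extends the example of \cite{DSZ}, which comes from the real projective plane. The description of local cohomology at monomial ideals by simplicial cohomology is in \cite{Mus}, and complexes with $n$-torsion were used for a related purpose in \cite{SW1}.

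\begin{proposition}\label{examples}
For all $c\ge3$ and $n\ge2$, there is an ideal $I$ generated by $c$ elements, in a polynomial ring $S$ over $\ZZ$, such that $\Ann_SH^c_I(S)=nS$. For each prime $p$ dividing $n$, the module $H^c_I(S)$ remains nonzero after localizing at the maximal ideal generated by $p$ and the variables.
\end{proposition}

\begin{proof}
We start with $c=4$. Let $\Delta$ be a two-dimensional simplicial complex on $\{1,\dots,r\}$ with $H^2(\Delta;\ZZ)\cong\ZZ/n$. For instance, triangulate a disc attached to a circle by a map of degree $n$. Let $\tau_1,\dots,\tau_s$ be the facets, and set
\[ S=\ZZ[x_1,\dots,x_s],\qquad m_i=\prod_{j\,:\,i\notin\tau_j}x_j,\qquad I_0=(m_1,\dots,m_r). \]
For $a\in\ZZ^s$, let $\Delta_a$ be the subcomplex generated by the $\tau_j$ with $a_j<0$. In the \v{C}ech complex on $m_1,\dots,m_r$, the summand indexed by $\rho\inc\{1,\dots,r\}$ is $\ZZ$ in degree $a$ if $\rho\notin\Delta_a$, and is zero otherwise. So the degree $a$ part is the relative cochain complex of the full simplex modulo $\Delta_a$, with a shift by one, and
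\[ H^4_{I_0}(S)_a\cong H^2(\Delta_a;\ZZ). \]
As $\dim\Delta=2$, this group is a quotient of $H^2(\Delta;\ZZ)$. Hence $n$ kills $H^4_{I_0}(S)$.

If all entries of $a$ are negative, the group is $\ZZ/n$, and multiplication by a monomial between two such degrees is bijective. The annihilator is a $\ZZ^s$-graded ideal, so it equals $nS$. A generator of one of these copies of $\ZZ/n$ has a graded annihilator contained in $(p,x_1,\dots,x_s)$, which gives the statement about localization.

Let $g_0=x_1\cdots x_s\in I_0$, and let $g_1,g_2,g_3$ be the first three elementary symmetric polynomials in $m_1,\dots,m_r$. Suppose that a prime $P$ contains $I=(g_0,g_1,g_2,g_3)$. It contains some $x_j$, and hence every $m_i$ with $i\notin\tau_j$. So the number $k$ of indices $i$ with $m_i\notin P$ is at most three. If $k>0$, then $g_k$ is congruent modulo $P$ to the product of these $m_i$, which is impossible. Thus $\sqrt I=\sqrt{I_0}$, and $I$ is the required ideal.

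For $c=3$ we use the reduction in \cite[Proposition~2.8]{HJ}, which builds on \cite{HKM}. The ideal $I'=(g_0g_2,\,g_1g_3,\,g_0g_3+g_1g_2)$ has the same radical as $(g_0,g_1)\cap(g_2,g_3)$, and the Mayer--Vietoris sequence gives $H^3_{I'}(S)\cong H^4_I(S)$.

To pass from $c$ to $c+1$, adjoin a variable $z$ and use
\[ H^{c+1}_{(I,z)}(S[z])\cong H^c_I(S)\otimes_\ZZ\big(\ZZ[z,z^{-1}]/\ZZ[z]\big).\qedhere \]
\end{proof}

\section{Associated primes of Matlis duals}\label{duals}

To prove Theorem~\ref{thmB}, we show that faithfulness of a torsion module over a complete local domain is detected by a single map to $E$. We need Chevalley's theorem for arbitrary families of ideals.

\begin{lemma}\label{chevalley}
Let $(R,\fm)$ be complete local, and let $(\fa_\lambda)$ be a family of ideals with intersection $\fa$. For each $n$, some finite intersection of the $\fa_\lambda$ is contained in $\fa+\fm^n$.
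\end{lemma}

\begin{proof}
Since $R/\fm^k$ is Artinian, there are finite intersections $\fb_1\supseteq\fb_2\supseteq\cdots$ such that $\fb_k+\fm^k$ is as small as possible for each $k$. Then $\fb_k\inc\fa_\lambda+\fm^k$ for all $k$ and $\lambda$, so $\bigcap_k\fb_k=\fa$. Apply Chevalley's theorem for descending chains \cite[Exercise~8.7]{Mat} in $R/\fa$.
\end{proof}

Mahmut\c{c}epo\u{g}lu \cite{Mah} proved the next theorem for modules over the ring of differential operators on a power series ring in characteristic zero. The topology and the open dense sets $U_n$ below are taken from that paper. The new point is that density needs only faithfulness. Our argument for this is in the spirit of Z\"oschinger's work on intersections of coassociated primes \cite{Zo}.

\begin{theorem}\label{baire}
Let $(R,\fm)$ be a complete local domain, and let $H$ be a faithful torsion $R$-module. Then $D(H)$ contains an element with zero annihilator.
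\end{theorem}

\begin{proof}
By Lemma~\ref{chevalley}, applied to the annihilators of its elements, $H$ has a countably generated faithful submodule. Maps to $E$ extend from submodules, so we may assume that $H$ is the union of a chain $H_1\inc H_2\inc\cdots$ of finitely generated submodules. Each $H_k$ has nonzero annihilator and $R$ is a domain, so $H/H_k$ is faithful. Hence so is $G_k:=D(H/H_k)$. The module $G=D(H)=\varprojlim G/G_k$ is a complete metric space in which the $G_k$ form a basis of open and closed neighborhoods of zero.

We first show that for all $k$ and $n$, there is a $g\in G_k$ with $\Ann(g)\inc\fm^n$. Suppose that $x$ lies in every associated prime of $G_k$. Then $G_k$ is the union of the closed submodules $(0:_{G_k}x^j)$. By the Baire category theorem one of them has nonempty interior, and so contains some $G_l$. Since $G_l$ is faithful, $x=0$. Lemma~\ref{chevalley} now gives distinct primes $P_1,\dots,P_t\in\Ass G_k$ whose intersection lies in $\fm^n$. Choose $g_i\in G_k$ with annihilator $P_i$. The sum of the modules $Rg_i\cong R/P_i$ is direct, since their associated primes are distinct. Thus $g=\sum g_i$ has annihilator $\bigcap P_i\inc\fm^n$.

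Let $U_n=\{f\in G\mid\Ann(f)\inc\fm^n\}$. If $f\in U_n$, then Lemma~\ref{chevalley} gives a $k$ with $\Ann(f|_{H_k})\inc\fm^n$, and so $f+G_k\inc U_n$. Hence $U_n$ is open.

To see that $U_n$ is dense, fix $k$ and $f\notin U_n$, and choose $r\neq0$ with $rf=0$. By the Artin--Rees lemma, $(\fm^{n'}:r)\inc\fm^n$ for some $n'$. Take $g\in G_k$ with $\Ann(g)\inc\fm^{n'}$. If $a(f+g)=0$, then $arg=0$, so $a\in\fm^n$. Thus $f+g\in U_n$.

By the Baire category theorem, there is an $f\in\bigcap_nU_n$. Its annihilator is zero.
\end{proof}

\begin{theorem}\label{ass}
Let $R$ be any local ring, and let $c\ge1$ satisfy $c\ge\cd(I,R)$. For a prime $P$, the following are equivalent:
\begin{enumerate}[\rm(a)]
\item $P\in\Ass_RD(H^c_I(R))$;
\item $H^c_I(R/P)$ is faithful over $R/P$;
\item $H^c_I(R/P)$ is not killed by any integer outside $P$.
\end{enumerate}
\end{theorem}

\begin{proof}
The submodule of $D(H^c_I(R))$ killed by $P$ is the Matlis dual of $H^c_I(R/P)$ over $R/P$. So we may assume that $R$ is a domain and $P=0$. Clearly (a) implies (b), and (b) implies (c).

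Assume (c), and choose $Q\inc\Rh$ as in Lemma~\ref{completion}. The module $H'=H^c_I(\Rh/Q)$ is faithful over $\Rh/Q$. Since $c\ge1$, we have $I\not\inc Q$, so $H'$ is a torsion module over $\Rh/Q$. By Theorem~\ref{baire}, there is an $\Rh$-linear map $f\colon H'\to(0:_EQ)\inc E$ with annihilator $Q$. The image of $H^c_I(R)$ generates $H'$ over $\Rh$. Therefore the composite $H^c_I(R)\to H'\to E$ has annihilator $Q\cap R=0$ in $R$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
If $H^c_I(R/P)\ne0$, then $\cd(I,R/P)=c$, and $H^c_I(R/P)$ is faithful over $R/P$ by Theorem~\ref{thmA}. Now apply Theorem~\ref{ass}.
\end{proof}

\begin{remark}
By Proposition~\ref{examples}, for every prime $p$ and every $c\ge3$, the equality \eqref{hellus} fails for some $c$-generated ideal in a regular local ring of mixed characteristic $(0,p)$. The zero ideal belongs to the right side but not to the left.
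\end{remark}

\section{Persistence of cohomological dimension}\label{perscd}

A module or algebra $S$ over a domain $R$ is \emph{solid} if $\Hom_R(S,R)\ne0$. Hochster and Jeffries conjectured that extension to a solid algebra preserves cohomological dimension, and observed that this holds whenever $H^c_I(R)$ is faithful \cite[\S3]{HJ}. So Theorem~\ref{thmA} proves their conjecture for domains containing a field. In fact faithfulness is not needed, and the conjecture holds even for the rings in Proposition~\ref{examples}.

\begin{proposition}\label{solid}
Let $R$ be a Noetherian domain, and let $S$ be a solid $R$-module. Then $\cd(I,S)=\cd(I,R)$ for every ideal $I$ of $R$.
\end{proposition}

\begin{proof}
We may assume that $I$ is proper. Let $c=\cd(I,R)$, so that $\cd(I,S)\le c$. The image of a nonzero map $S\to R$ is a nonzero ideal $\fa$, and $\Supp\fa=\Spec R$. By Lemma~\ref{basic}(b), $H^c_I(\fa)\ne0$. By right exactness, $H^c_I(S)$ maps onto $H^c_I(\fa)$.
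\end{proof}

\end{document}
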